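\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\pe}{\mathbf{E}}
\newcommand{\pp}{\mathbf{Pr}}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\rect}{\mathrm{Rect}}
\newcommand{\brick}{\mathrm{Brick}}

\title{The best approximation ratio for maximum independent set\\ in graphs of boxicity $d$ is $(\log n)^{\Theta(d)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A box in $\rr^d$ is a product of $d$ closed intervals. A graph has \emph{boxicity} at most $d$ if its vertices can be mapped to such boxes so that the edges are exactly the intersecting pairs.

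One reason to look for such a representation is that it helps in finding large independent sets. For $n$ boxes in $\rr^d$, divide and conquer gives the approximation ratio $O(\log^{d-2}n)$. It loses a logarithmic factor for every dimension after the second.

We show that an exponent linear in $d$ is unavoidable. Assume that NP has no deterministic quasi-polynomial time algorithms. Then for every fixed $d\ge3$ and $\epsilon>0$, no polynomial time algorithm achieves the ratio $(\log n)^{\frac12\lfloor (d-1)/2\rfloor-\epsilon}$, even when the boxes are given and unweighted. Thus the exponent $d-2$ is optimal up to a factor of $4$. In three dimensions, the best ratio lies between $(\log n)^{1/2-\epsilon}$ and $O(\log n)$.

We also show that, under the randomized Exponential Time Hypothesis and for large constant $r$, the best ratio achievable in time $2^{O(n^{1/r})}$ is $r^{\Theta(d)}$.
\end{abstract}

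\section{Introduction}

The intersection graph of a finite family of sets has a vertex for each set and an edge for each two sets with a common point. Closed intervals of the real line give the interval graphs. Products of $d$ closed intervals are called $d$--dimensional boxes. The \emph{boxicity} of a graph $G$, defined by Roberts \cite{Roberts}, is the least $d$ for which some family of $d$--dimensional boxes has intersection graph $G$. Such a family is a \emph{box representation} of $G$.

Chandran, Francis and Sivadasan \cite{CFS} showed how to construct a box representation in $\lceil(\Delta+2)\ln n\rceil$ dimensions for any graph with $n$ vertices and maximum degree $\Delta$. The largest boxicity for a given $\Delta$ is now known to be $\Theta(\Delta\log\Delta)$ \cite{ABC,GMNS}. The motivation in \cite{CFS} was algorithmic: how much easier do hard problems become once a low dimensional representation is available? Their example for approximation was the maximum independent set problem, which on general graphs is NP-hard to approximate within $n^{1-\epsilon}$ \cite{Zuck}.

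For rectangles this problem has seen much progress. The early logarithmic ratios \cite{AKS,BDMR} were improved to $O(\log\log n)$ by Chalermsook and Chuzhoy \cite{CC09}, and to a constant by Mitchell \cite{Mitchell}; see also \cite{Galvez}. Adamaszek and Wiese \cite{AW} gave a quasi-polynomial time approximation scheme. In higher dimensions, the best known ratio comes from reducing to the plane by the divide and conquer method of \cite{AKS}. This gives $O(\log^{d-2}n)$ for every fixed $d\ge3$; see Bhore and Chan \cite{BC} for a fast implementation.

Much less is known about lower bounds. Chleb\'{\i}k and Chleb\'{\i}kov\'a \cite{Chlebik} singled out the approximability of this problem as a challenging open question, and proved APX-hardness for each fixed $d\ge3$, with the explicit factor $245/244$. Tomon \cite{Tomon} constructed families on which the natural linear programming relaxation is off by a factor of $\Omega((\log n/\log\log n)^{d-2})$. This limits one method, but not algorithms in general. For the different problem of hitting boxes in $\rr^3$ with points from a given set, Elbassioni, Gajjala and Ray \cite{EGR} recently ruled out every constant ratio. We know of no published hardness factor for independent sets of boxes that grows with $n$ in a fixed dimension. In this paper we prove such a bound, with the right order of exponent in every dimension $d\ge3$.

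\subsection{Our Results}

Fix $d\ge3$ and $\epsilon>0$, and put $D=\lfloor(d-1)/2\rfloor$. Let QP be the class of problems solvable in deterministic time $2^{(\log N)^{O(1)}}$ on inputs of size $N$.

\begin{enumerate}
\item Unless $\mathrm{NP}\subseteq\mathrm{QP}$, the maximum independent set of $n$ given boxes in $\rr^d$ cannot be approximated within $(\log n)^{D/2-\epsilon}$ in polynomial, or even quasi-polynomial, time (Theorem \ref{thm:main}).

\item Since $D/2\ge(d-2)/4$, the best exponent of $\log n$ then lies between $(d-2)/4$ and $d-2$. For $d=3$ it lies between $1/2$ and $1$. We do not determine its exact value.

\item Under the randomized Exponential Time Hypothesis, for every large constant $r$, the ratio $r^{D/2-\epsilon}$ cannot be achieved in time $2^{O(n^{1/r})}$ (Theorem \ref{thm:tradeoff}). A simple algorithm achieves the ratio $O(r^d)$ in this time (Lemma \ref{lem:algo}).
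\end{enumerate}

The proof has two parts. The first builds a constraint system in which a set of density $1/L$ satisfies many constraints in the yes case, while density nearly $1/\sqrt L$ is needed in the no case. The second draws this system at $L$ scales in each of $D$ coordinate planes, and gains a factor of nearly $\sqrt L$ from each plane. The difficulty is to make these gains multiply, since independence numbers are not multiplicative under products of box families. To overcome it, we assign the constraints by a hash function of all the coordinates, and show that packings of boxes are too simple to exploit this function.

Several ingredients come from earlier work. Nesting a construction inside probes goes back to Burling \cite{Burling}, and our layers resemble the multilayered PCP of \cite{DGKR}. The bricks of Section \ref{sec:rand} are adapted from the equal volume blocks of Tomon \cite{Tomon}. A remark of Pach and Tardos recorded there shows that such blocks have few maximal packings; Lemma \ref{lem:bricks} is a local form of that remark. Products of three dimensional configurations are used for extremal purposes in \cite{Tomon2}. Cylinder intersections come from multiparty communication complexity \cite{BNS}. The sources of the analytic tools are given in Section \ref{sec:pairs}.

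\subsection{Definitions and Notations}

We write $[m]=\{1,\ldots,m\}$, and logarithms are to base $2$. The density of a subset $C$ of a finite ground set is denoted by $\mu(C)$. Elements of a finite set are chosen uniformly unless another distribution is specified, and $\|f\|_s=(\pe|f|^s)^{1/s}$. Constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on $d$, on $\epsilon$ and on the parameter $\gamma$ introduced below.

For a family $\mathcal F$ of $n$ boxes, $\alpha(\mathcal F)$ is the largest number of pairwise disjoint members. An algorithm \emph{approximates within} $\varrho$ if it outputs a number between $\alpha(\mathcal F)/\varrho$ and $\alpha(\mathcal F)$. Our lower bounds therefore apply even if no independent set has to be produced. By sorting, the end points on each axis can be replaced by distinct integers in $[0,2n)$ without changing the intersection graph.

\begin{defn}[Pair System]
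A pair system $(B,E)$ consists of a finite set $B$ of \emph{probes}, split into two halves $B_1$ and $B_2$ of equal size, and a list $E$ of \emph{constraints}, possibly with repetitions. A \emph{pair} is a set $\{b_1,b_2\}$ with $b_1\in B_1$ and $b_2\in B_2$, and a constraint is a set of pairs. A set $C\subseteq B$ \emph{satisfies} a constraint $e$ if $a\subseteq C$ for some pair $a\in e$. The fraction of $E$ satisfied by $C$ is denoted by $\sat(C)$.

A set $C\subseteq B^D$ \emph{satisfies} $(e_1,\ldots,e_D)\in E^D$ if there are pairs $a_j\in e_j$ with $a_1\times\cdots\times a_D\subseteq C$.
\end{defn}

\begin{defn}[Mixing Map]\label{def:mix}
Let $L$ be a positive integer and $Y$ a finite set. Write the elements of $Y^{D+1}$ as $y=(y_0,\ldots,y_D)$. A \emph{cylinder intersection} is a set $H_0\cap\cdots\cap H_D\subseteq Y^{D+1}$, where membership in $H_j$ does not depend on $y_j$. A set is \emph{simple} if it is a union of at most $L^D$ cylinder intersections. A map $h$ from $Y^{D+1}$ to a finite set $\mathcal E$ is \emph{$\delta$--mixing} if every family $(Z_e)_{e\in\mathcal E}$ of simple sets satisfies
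$$
\pp_y[\,y\in Z_{h(y)}\,]~\le~\pp_{y,e}[\,y\in Z_e\,]+\delta ,
$$
where $y\in Y^{D+1}$ and $e\in\mathcal E$ are independent and uniform.
\end{defn}

Note that an intersection of cylinder intersections is again a cylinder intersection.

\subsection{Unique Games and Hypercontractivity}

A \emph{unique game} with $m$ labels is a bipartite multigraph with sides $U$ and $V$ in which every edge carries a permutation $\pi$ of $[m]$. A labelling $\sigma:U\cup V\to[m]$ satisfies the edge $(u,v,\pi)$ if $\sigma(v)=\pi(\sigma(u))$. The \emph{value} of the game is the largest fraction of edges satisfied by a labelling. We use the following standard consequence of the $2$-to-$2$ Games Theorem. It holds with any constant below $1/2$ in place of $1/3$.

\begin{thm}[\cite{DKKMS,KMS}]\label{thm:ug}
For every $\eta>0$ there is an $m=m(\eta)$ for which it is NP-hard to distinguish unique games with $m$ labels and value at least $1/3$ from those with value at most $\eta$.
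\end{thm}

We call these games \emph{yes instances} and \emph{no instances}, respectively. We also need the hypercontractive inequality.

\begin{thm}[Bonami; see {\cite[Chapter 9]{OD}}]\label{thm:bonami}
If $Z$ is a multilinear polynomial of degree at most $j$ in independent uniform signs, then $\|Z\|_s\le(s-1)^{j/2}\|Z\|_2$ for all $s\ge2$.
\end{thm}

\section{The randomized construction}\label{sec:rand}

Our starting point is the following lemma, which is proved in Section \ref{sec:pairs}.

\begin{lem}\label{lem:pairs}
Fix $D\ge1$ and $0<\gamma\le1/2$. There are a constant $\eta>0$ and an integer $q\ge\max(D,4)$ with the following property. Given a unique game of size $N$ with $m(\eta)$ labels and a number $L=q^R$, where $R$ is a positive integer, we can construct a pair system $(B,E)$ in time $N^{O(R)}$. Each constraint has $L$ pairs, $|E|\ge2$ is a power of two, and:
\begin{enumerate}
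\item[(a)] for a yes instance, some $T\subseteq B$ has $\mu(T)=1/L$ and $\sat(T)\ge L^{-\gamma}$;
\item[(b)] for a no instance, every $C\subseteq B$ has $\sat(C)\le L^{1/2+\gamma}\mu(C)+L^{-2D}$.
\end{enumerate}
\end{lem}

Throughout this section $(B,E)$ is this pair system and $\lambda=L^{1/2+\gamma}$. Thus $1\le\lambda\le L$.

\begin{lem}\label{lem:product}
For a no instance, every $C\subseteq B^D$ satisfies at most a fraction $\lambda^D\mu(C)+L^{-D}$ of $E^D$.
\end{lem}
\begin{proof}
Define sets $C_j\subseteq E^j\times B^{D-j}$, starting with $C_0=C$. Put $(e_1,\ldots,e_j,b_{j+1},\ldots,b_D)$ in $C_j$ if the set
$$
\{b\in B:(e_1,\ldots,e_{j-1},b,b_{j+1},\ldots,b_D)\in C_{j-1}\}
$$
satisfies $e_j$. Applying Lemma \ref{lem:pairs}(b) to each of these sets and averaging, we get $\mu(C_j)\le\lambda\mu(C_{j-1})+L^{-2D}$. Since $D,\lambda\le L$,
$$
\mu(C_D)\le\lambda^D\mu(C)+D\lambda^{D-1}L^{-2D}\le\lambda^D\mu(C)+L^{-D}.
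$$
Suppose that $a_1\times\cdots\times a_D\subseteq C$ with $a_j\in e_j$. Induction on $j$ gives $\{(e_1,\ldots,e_j)\}\times a_{j+1}\times\cdots\times a_D\subseteq C_j$. So every tuple satisfied by $C$ lies in $C_D$.
\end{proof}

We now draw the pair system in the plane. Let $\beta=|B_1|=|B_2|$. Inside the square $[-2\beta,2\beta]^2$, give the $i$th probe of $B_2$ the square
$$
[2i-1,\,2i]\times[2(\beta-i)+1,\,2(\beta-i)+2],
$$
and give the $i$th probe of $B_1$ the reflection of this square in the origin. We call this arrangement the \emph{double staircase}. For the $i$th probe of $B_1$ and the $i'$th probe of $B_2$, the smallest rectangle containing both squares is
$$
[-2i,\,2i']\times[-2(\beta-i)-2,\,2(\beta-i')+2].
$$
It contains the origin. It meets no other probe square, since the other squares of $B_2$ lie above it or to its right, and those of $B_1$ lie below it or to its left.

Next we repeat this picture at many scales. Let $Y$ be a finite set, and consider words over the alphabet $\Gamma=Y\times B$. We write $w(y,b)$ for the word $w$ followed by the letter $(y,b)$. Each word $w$ receives a square $S(w)$ and an interval $I(w)$, starting with the unit square and the unit interval for the empty word.
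\begin{itemize}
\item Inside $S(w)$, place pairwise disjoint squares $S(w;y)$, one for each $y\in Y$. Inside each $S(w;y)$, place a scaled double staircase. The square of the probe $b$ in it is $S(w(y,b))$.
\item Inside $I(w)$, place pairwise disjoint intervals $I(w;y)$, one for each $y\in Y$. Inside each $I(w;y)$, place pairwise disjoint intervals $I(w(y,b))$, one for each $b\in B$.
\end{itemize}
Thus $S(w)$ meets $S(w')$ exactly when one of the two words is a prefix of the other, and the same holds for $I(w)$ and $I(w')$. For a pair $a$, let $\rect(w,y,a)\subseteq S(w;y)$ be the smallest rectangle containing the two squares $S(w(y,b))$ with $b\in a$. It contains the centre of $S(w;y)$. Among the squares of words of length $|w|+1$, it meets only these two.

A \emph{type} is an integer vector $t=(t_0,\ldots,t_D)$ with $0\le t_1,\ldots,t_D\le L-1$ and $t_0+\cdots+t_D=D(L-1)$. There are $L^D$ types. A \emph{cell} of type $t$ is a tuple of words $w=(w_0,\ldots,w_D)$ with $|w_j|=t_j$. A \emph{site} $(w,y)$ consists of a cell $w$ and an element $y\in Y^{D+1}$. Every type has the same number of sites, namely
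$$
W=|\Gamma|^{D(L-1)}\,|Y|^{D+1}.
$$

\noindent\textbf{BOXES}

Input: The pair system $(B,E)$ and a map $h:Y^{D+1}\to E^D$.

Output: A family $\mathcal F$ of boxes in $\rr^{2D+1}$.

\noindent\textbf{begin}

step1. For each site $(w,y)$, compute $(e_1,\ldots,e_D)=h(y)$.

step2. For each such site and each choice of pairs $a_1\in e_1,\ldots,a_D\in e_D$, output the box
$$
I(w_0;y_0)\times\rect(w_1,y_1,a_1)\times\cdots\times\rect(w_D,y_D,a_D).
$$
\noindent\textbf{end.}

\medskip
If $d=2D+2$, we multiply every box by $[0,1]$, which changes no intersection. The number of boxes is $n=L^{2D}W$, so
\begin{equation}\label{eq:size}
\log n=O(L\log|\Gamma|).
\end{equation}
Using the same regular pattern at every scale, we need only rational coordinates with $O(L\log|\Gamma|)$ bits. Hence the procedure takes time $2^{O(L\log|\Gamma|)}$.

The only property required of $h$ is that it be $L^{-D}$--mixing. A random map will do.

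\begin{lem}\label{lem:random}
Let $0<\delta\le1$ and $|Y|\ge(D+1)|\mathcal E|L^D/\delta^2$. A uniformly random map $h:Y^{D+1}\to\mathcal E$ is $\delta$--mixing with probability at least $2/3$.
\end{lem}
\begin{proof}
Put $x=\delta^2|Y|^{D+1}\ge1$. A cylinder intersection is described by $(D+1)|Y|^D$ bits. Hence a family $(Z_e)$ of simple sets is described by $(D+1)|Y|^DL^D|\mathcal E|\le x$ bits. For a fixed family, the events $y\in Z_{h(y)}$ are independent for different $y$, and their average probability is $\pp_{y,e}[y\in Z_e]$. By Hoeffding's inequality, this family violates Definition \ref{def:mix} with probability at most $\exp(-2x)$. Finally, $2^x\exp(-2x)<1/3$.
\end{proof}

\begin{lem}\label{lem:yes}
Let $h$ be $L^{-D}$--mixing. For a yes instance, $\alpha(\mathcal F)\ge\frac12\,3^{-D}L^{(1-\gamma)D}\,W$.
\end{lem}
\begin{proof}
Let $T$ be as in Lemma \ref{lem:pairs}(a). Call a cell $w$ \emph{clean} if no letter of $w_1,\ldots,w_D$ has its probe in $T$. In every type, the fraction of clean cells is at least $(1-1/L)^{D(L-1)}\ge3^{-D}$.

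Call a tuple $e\in E^D$ \emph{good} if $T$ satisfies all its $D$ constraints. Apply Definition \ref{def:mix} with $Z_e=\emptyset$ for good $e$ and $Z_e=Y^{D+1}$ otherwise. It shows that $h(y)$ is good for at least a fraction $L^{-\gamma D}-L^{-D}\ge L^{-\gamma D}/2$ of all $y$.

At every site $(w,y)$ with $w$ clean and $h(y)$ good, select one box whose pairs $a_1,\ldots,a_D$ all lie in $T$. This gives the required number of boxes. We check that the boxes selected at two different sites $(w,y)$ and $(w',y')$, of types $t$ and $t'$, are disjoint.

\smallskip
\noindent\emph{Case 1: $t=t'$.} For some $j$ we have $(w_j,y_j)\ne(w'_j,y'_j)$, while $|w_j|=|w'_j|$. If $j=0$, the intervals $I(w_0;y_0)$ and $I(w'_0;y'_0)$ are disjoint. Otherwise the $j$th factors lie in the disjoint squares $S(w_j;y_j)$ and $S(w'_j;y'_j)$.

\smallskip
\noindent\emph{Case 2: $t\ne t'$.} The types differ at some $j\ge1$, say $t_j<t'_j$. Let $w''$ be the prefix of $w'_j$ of length $t_j+1$. The $j$th factor of the second box lies in $S(w'')$. The $j$th factor of the first box can meet $S(w'')$ only if the last letter of $w''$ has its probe in $a_j\subseteq T$. This is impossible because $w'$ is clean.
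\end{proof}

For no instances we use smaller auxiliary boxes. For a site $(w,y)$ and $b=(b_0,\ldots,b_D)\in B^{D+1}$, let
$$
\brick(w,y,b)=I(w_0(y_0,b_0))\times S(w_1(y_1,b_1))\times\cdots\times S(w_D(y_D,b_D)).
$$
The type of this \emph{brick} is the type of $w$. Distinct bricks of the same type are disjoint. A \emph{packing} is a family of pairwise disjoint bricks.

\begin{lem}\label{lem:bricks}
Let $\mathcal P$ be a packing that is maximal under inclusion. Then $|\mathcal P|\le W|B|^{D+1}$. Moreover, for every cell $w$ and every $b\in B^{D+1}$, the set $\{y:\brick(w,y,b)\in\mathcal P\}$ is a cylinder intersection.
\end{lem}
\begin{proof}
Each brick is given by $D+1$ words of total length $DL+1$. Choose $D+1$ independent random words, each of length $DL+1$. The probability that the words of a given brick are prefixes of the corresponding random words is $|\Gamma|^{-(DL+1)}$. If this happens for two bricks, then they intersect. Therefore $|\mathcal P|\le|\Gamma|^{DL+1}=W|B|^{D+1}$.

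Let $w$ have type $t$. By maximality, $\brick(w,y,b)$ belongs to $\mathcal P$ if and only if it misses every member of $\mathcal P$ whose type is not $t$. Let $P$ be such a member, of type $t'$. As $t$ and $t'$ have the same sum, we can fix an index $j=j(P)\in\{0,\ldots,D\}$ with $t'_j<t_j$. The $j$th word of $P$ has length $t'_j+1\le|w_j|$. So the $j$th factors of $P$ and $\brick(w,y,b)$ meet exactly when this word is a prefix of $w_j$. In particular, whether the two bricks meet does not depend on $y_j$.

Let $H_j$ be the set of $y$ for which $\brick(w,y,b)$ misses all $P$ with $j(P)=j$. Membership in $H_j$ does not depend on $y_j$, and the set in the statement is $H_0\cap\cdots\cap H_D$.
\end{proof}

\begin{lem}\label{lem:no}
Let $h$ be $L^{-D}$--mixing. For a no instance, $\alpha(\mathcal F)\le3\lambda^DW$.
\end{lem}
\begin{proof}
Let $\mathcal I\subseteq\mathcal F$ consist of pairwise disjoint boxes. The boxes of one site have a common point, so $\mathcal I$ has at most one box at each site. The box with site $(w,y)$ and pairs $a_1,\ldots,a_D$ contains $\brick(w,y,b)$ for every $b\in B\times a_1\times\cdots\times a_D$. These bricks, taken over all boxes of $\mathcal I$, form a packing. Extend it to a maximal packing $\mathcal P$.

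Fix a cell $w$ and a probe $b_0$. For $y\in Y^{D+1}$ and $e=(e_1,\ldots,e_D)\in E^D$, define
$$
C_y=\{(b_1,\ldots,b_D):\brick(w,y,(b_0,b_1,\ldots,b_D))\in\mathcal P\},\qquad
Z_e=\{y:C_y\mbox{ satisfies }e\}.
$$
Then
$$
Z_e=\bigcup_{a_1\in e_1,\ldots,a_D\in e_D}~~\bigcap_{b\in\{b_0\}\times a_1\times\cdots\times a_D}\{y:\brick(w,y,b)\in\mathcal P\}.
$$
The union has $L^D$ terms, so $Z_e$ is simple by Lemma \ref{lem:bricks}. If $\mathcal I$ has a box at the site $(w,y)$, then $y\in Z_{h(y)}$.

Let $\mathcal I_w$ and $\mathcal P_w$ be the members of $\mathcal I$ and $\mathcal P$ with cell $w$. The mixing property and Lemma \ref{lem:product} give
$$
\frac{|\mathcal I_w|}{|Y|^{D+1}}~\le~\pp_{y,e}[\,C_y\mbox{ satisfies }e\,]+L^{-D}~\le~\lambda^D\,\pe_y\,\mu(C_y)+2L^{-D}.
$$
The average of $\pe_y\,\mu(C_y)$ over $b_0\in B$ is $|\mathcal P_w|/|\Gamma|^{D+1}$. Hence
$$
|\mathcal I_w|~\le~\lambda^D\frac{|\mathcal P_w|}{|B|^{D+1}}+2L^{-D}|Y|^{D+1}.
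$$
Sum this over the $L^D|\Gamma|^{D(L-1)}$ cells. By Lemma \ref{lem:bricks}, $|\mathcal I|\le\lambda^DW+2W\le3\lambda^DW$.
\end{proof}

Comparing an estimate of $\alpha(\mathcal F)$ with the bounds in Lemmas \ref{lem:yes} and \ref{lem:no}, we obtain the following.

\begin{cor}\label{cor:gap}
Let $h$ be $L^{-D}$--mixing. An approximation of $\alpha(\mathcal F)$ within any ratio smaller than
$$
g=\frac{L^{(1/2-2\gamma)D}}{2\cdot3^{D+1}}
$$
distinguishes yes instances from no instances.
\end{cor}

We use the randomized Exponential Time Hypothesis in the following form: no bounded error randomized algorithm solves 3SAT on $\nu$ variables in time $2^{o(\nu)}$.

\begin{thm}\label{thm:tradeoff}
Fix $d\ge3$ and $\epsilon>0$, and assume the randomized Exponential Time Hypothesis. For every sufficiently large constant $r$, no algorithm with running time $2^{O(n^{1/r})}$ approximates the maximum independent set of $n$ boxes in $\rr^d$ within $r^{D/2-\epsilon}$.
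\end{thm}
\begin{proof}
We may assume $\epsilon<1/2$. Put $\gamma=\epsilon/(5D)$, and take $\eta$ and $q$ from Lemma \ref{lem:pairs}. Theorem \ref{thm:ug} turns a formula on $\nu$ variables into a unique game of size $N=\nu^{O(1)}$.

Let $L$ be the largest power of $q$ not exceeding $r^{1-\gamma}$. Take $|Y|=(D+1)|E|^DL^{3D}$ and run \textbf{BOXES} with a random $h$. By Lemma \ref{lem:random}, $h$ is $L^{-D}$--mixing with probability at least $2/3$.

Since $\log|\Gamma|=O(\log L\log N)$, equation (\ref{eq:size}) gives $n\le\nu^{O(L\log L)}$, with an implied constant independent of $r$. So $n^{1/r}\le\sqrt\nu$ when $r$ is large. Also $g=\Omega(r^{D/2-\epsilon/2})$, which exceeds $r^{D/2-\epsilon}$ when $r$ is large. By Corollary \ref{cor:gap}, an algorithm as in the statement would solve 3SAT with bounded error in time $2^{O(\sqrt\nu)}$.
\end{proof}

\subsection{An almost matching algorithm}

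Divide and conquer with a large branching factor shows that the exponent in Theorem \ref{thm:tradeoff} has the right order. We include the routine argument.

\begin{lem}\label{lem:algo}
Let $\mathcal F$ be a family of $n$ boxes in $\rr^d$, let $s\le\log(2n)$ be a positive integer, and let $c=\lceil(2n)^{1/s}\rceil$. We can find at least $\alpha(\mathcal F)/s^d$ pairwise disjoint boxes in time $n^{O(c^d)}$.
\end{lem}
\begin{proof}
Write the end points in base $c$ with $s$ digits. The \emph{stem} of an interval is the longest common prefix of its two end points. Divide the boxes into $s^d$ classes according to the lengths of their $d$ stems. Divide each class into groups according to the stems themselves. Boxes in different groups of one class are disjoint.

Each interval contains a number consisting of its stem, one further digit, and then zeros. So the boxes of one group are pierced by $c^d$ points, and exhaustive search solves the group exactly in time $n^{O(c^d)}$. This solves every class exactly, and we return the best of these solutions.
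\end{proof}

With $s=(d+1)\lceil r\rceil$ we get the ratio $O(r^d)$ in time $2^{O(n^{1/r})}$. Letting $s$ grow slowly, we get any fixed positive power of $\log n$ as a ratio in time $2^{n^{o(1)}}$. Hence no polynomial time reduction from 3SAT can prove a polylogarithmic hardness factor, unless the Exponential Time Hypothesis fails. This is why the reduction in the next section takes quasi-polynomial time.

\section{Derandomization}

Randomness was used only to choose $h$. A mixing map into $E^D$ is too large to be found by exhaustive search. We therefore search for a mixing map with a single output bit, and combine many copies of it.

\begin{lem}\label{lem:derand}
Let $s$ be a positive integer. In deterministic time $2^{(sL)^{O(1)}}$ we can construct an $L^{-D}$--mixing map $h:Y^{D+1}\to\{0,1\}^s$ with $\log|Y|=O(s\log(sL))$.
\end{lem}
\begin{proof}
Put $\delta=L^{-D}/s$ and let $|Y_0|=2(D+1)L^{3D}s^2$. By Lemma \ref{lem:random}, a $\delta$--mixing map $h_0:Y_0^{D+1}\to\{0,1\}$ exists. We find one by testing every map against every family of two simple sets. This takes time $2^{O(|Y_0|^{D+1})}$.

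Let $Y=Y_0^s$. Regard $y\in Y^{D+1}$ as a tuple $(y^1,\ldots,y^s)$, where $y^i\in Y_0^{D+1}$ lists the $i$th entries of $y_0,\ldots,y_D$. Define $h(y)=(h_0(y^1),\ldots,h_0(y^s))$.

Let $(Z_e)$ be a family of simple subsets of $Y^{D+1}$, and let $z_1,\ldots,z_s$ be independent random bits. For $0\le i\le s$ put
$$
p_i=\pp\big[\,y\in Z_{(z_1,\ldots,z_i,\,h_0(y^{i+1}),\ldots,h_0(y^s))}\,\big].
$$
To compare $p_{i-1}$ with $p_i$, fix $z_1,\ldots,z_{i-1}$ and all $y^{i'}$ with $i'\ne i$. The two values of the $i$th bit of the subscript now define two sets of values of $y^i$. Both are simple subsets of $Y_0^{D+1}$, because restricting a cylinder intersection in this way gives a cylinder intersection. As $h_0$ is $\delta$--mixing, averaging over the fixed values gives $p_{i-1}\le p_i+\delta$. Therefore $p_0\le p_s+L^{-D}$, as required.
\end{proof}

\begin{thm}\label{thm:main}
Fix $d\ge3$ and $\epsilon>0$. If a quasi-polynomial time algorithm approximates the maximum independent set of $n$ given boxes in $\rr^d$ within
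$$
(\log n)^{\frac12\lfloor(d-1)/2\rfloor-\epsilon},
$$
then $\mathrm{NP}\subseteq\mathrm{QP}$.
\end{thm}
\begin{proof}
Again assume $\epsilon<1/2$, put $\gamma=\epsilon/(5D)$, and take $\eta$ and $q$ from Lemma \ref{lem:pairs}. Given a unique game of large size $N$, let $L$ be the least power of $q$ with $L\ge(\log N)^{1/\gamma}$, and construct $(B,E)$. Identify $E^D$ with $\{0,1\}^s$, where
$$
s=D\log|E|=O(\log L\log N)=O(L^\gamma\log L).
$$
Take $h$ from Lemma \ref{lem:derand} and run \textbf{BOXES}.

We have $\log|\Gamma|=O(L^\gamma\log^2L)$, so (\ref{eq:size}) gives $\log n\le L^{1+2\gamma}$. Since $L=(\log N)^{O(1)}$, both the construction and the assumed algorithm take time $2^{(\log N)^{O(1)}}$. For large $N$, the ratio of the algorithm is
$$
(\log n)^{D/2-\epsilon}~\le~L^{D/2+\gamma D-\epsilon}~=~L^{(1/2-4\gamma)D}~<~g.
$$
By Corollary \ref{cor:gap} and Theorem \ref{thm:ug}, we have solved an NP-hard problem in quasi-polynomial time.
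\end{proof}

\section{From unique games to pair systems}\label{sec:pairs}

It remains to prove Lemma \ref{lem:pairs}. We compose the game with the noise test of Khot, Kindler, Mossel and O'Donnell \cite{KKMO} over an alphabet of constant size $q$, and repeat the result $R$ times in parallel. Two prover games with nearly optimal soundness for a constant alphabet are due to Minzer and Zheng \cite{MZ}. Here we need an estimate that also holds for small sets and loses nothing under repetition. Following Dinur and Steurer \cite{DS}, we obtain it as a norm inequality for vector valued functions.

Fix an integer $k\ge11D/\gamma$. Let $\ell$ be a multiple of $2k$ such that $q=2^\ell$ satisfies $q^{1/k}\ge3(2k)^k$. In particular $q^{1/k}\ge9$ and $q\ge\max(D,4)$. Put
$$
\rho=q^{-1/(2k)},\qquad p=\frac{2k}{k-1},\qquad K=(2k)^{2\ell k^2+8},\qquad H=2Kkq .
$$
Choose $\eta>0$ so small that
\begin{equation}\label{eq:eta}
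2Kq\,(4H^2\eta)^{1/k}\le1 .
\end{equation}
None of these constants depends on the number of labels $m=m(\eta)$.

\subsection{Functions with small influences}

Let $\ff$ be the group $\{0,1\}^\ell$ under addition modulo $2$. A character of $\ff^m$ has the form $\chi(x)=\prod_i\chi_i(x_i)$, where each $\chi_i$ is a $\pm1$ valued character of $\ff$. Its \emph{support} is the set of $i$ with $\chi_i\ne1$, and its \emph{degree} is the size of its support.

For $F:\ff^m\to\rr$ with Fourier expansion $F=\sum_\chi\widehat F(\chi)\chi$, let $F^{\le k}$ be the sum of the terms of degree at most $k$. Let $\Inf_i(F)$ be the sum of $\widehat F(\chi)^2$ over the characters of degree at most $k$ whose support contains $i$. Then $\sqrt{\Inf_i}$ is a seminorm, and $\sum_i\Inf_i(F)\le k\|F^{\le k}\|_2^2$.

The next lemma is an elementary substitute for the invariance principle of \cite{MOO}. What matters is that the first coefficient does not depend on $q$.

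\begin{lem}\label{lem:fourier}
Every $F:\ff^m\to\rr$ satisfies
$$
\|F^{\le k}\|_2^2~\le~2(2k)^k\,\|F\|_{2k/(2k-1)}^2+K\max_i\Inf_i(F).
$$
\end{lem}
\begin{proof}
Let $P=F^{\le k}$ and $c_\chi=|\widehat P(\chi)|$. By scaling we may assume $\|P\|_2=1$. We may also assume $\Inf_i(F)\le1/K$ for all $i$, since otherwise there is nothing to prove. The moment $\pe P^{2k}$ is at most the sum of $c_{\chi^1}\cdots c_{\chi^{2k}}$ over all tuples of characters with $\chi^1\cdots\chi^{2k}=1$. We split these tuples into two kinds.

\smallskip
\noindent\emph{Case 1: every index lies in at most two of the supports.} Then every index $i$ lies in either none or exactly two, and in the latter event the two characters have the same $i$th factor. Take an independent uniform sign $\xi_{i,\psi}$ for every $i\in[m]$ and every nontrivial character $\psi$ of $\ff$. Let $Z=\sum_\chi c_\chi\prod_{i:\chi_i\ne1}\xi_{i,\chi_i}$, so that $\|Z\|_2=1$. Every tuple of this kind contributes its product to $\pe Z^{2k}$, and no contribution to this moment is negative. By Theorem \ref{thm:bonami}, the total is at most $(2k)^{k^2}$.

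\smallskip
\noindent\emph{Case 2: some index lies in at least three of the supports.} Let $Q=\sum_\chi c_\chi\chi$ and $Q_i=\sum_{\chi:\chi_i\ne1}c_\chi\chi$. These are polynomials of degree at most $\ell k$ in $\ell m$ independent signs. Choose the index and three of the positions whose supports contain it. By H\"older's inequality and Theorem \ref{thm:bonami}, the total is at most
$$
(2k)^3\sum_i\pe\big[Q_i^3Q^{2k-3}\big]~\le~(2k)^{\ell k^2+3}\sum_i\Inf_i(F)^{3/2}~\le~(2k)^{\ell k^2+3}\,kK^{-1/2}~\le~1.
$$

Hence $\pe P^{2k}\le2(2k)^{k^2}$, and so $\|P\|_{2k}^2\le2(2k)^k$. Now $1=\pe[FP]\le\|F\|_{2k/(2k-1)}\|P\|_{2k}$, and squaring completes the proof.
\end{proof}

\subsection{The noise test and its repetition}

First replace each $u\in U$ by $\deg(u)$ copies. A \emph{random edge} $(u,v,\pi)$ now means a uniform edge of the original game, with its end in $U$ replaced by a uniform copy. This does not change the value, because each original vertex may take the label of a random copy. We keep the name $U$ for the set of copies, so the end $u$ of a random edge is uniform in $U$. We discard isolated vertices and give $V$ the distribution of the other end.

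Let $X=U\times\ff^m$ and $X'=V\times\ff^m$, with the product distributions. A \emph{step} from $(v,x)\in X'$ is made as follows. Choose a random edge $(u,v,\pi)$ conditioned on $v$. Form $y\in\ff^m$ by independently keeping each coordinate of $x$ with probability $\rho$ and resampling it uniformly otherwise. The step ends at $(u,y\circ\pi)\in X$, where $(y\circ\pi)_j=y_{\pi(j)}$. A step from a random point of $X'$ ends at a uniform point of $X$.

An element $z\in\ff$ acts on $X$ by $(u,x)+z=(u,(x_1+z,\ldots,x_m+z))$. Every orbit has $q$ points. For $f:X\to\rr$, let $(Af)(v,x)$ be the expected value of $f$ at the end of a step from $(v,x)$. Let $(Mf)(u,x)$ be the average of $f$ over the orbit of $(u,x)$.

\begin{lem}\label{lem:vector}
Consider a no instance. Let $\Omega$ be a finite probability space, and let $f_\omega:X\to[0,\infty)$ for each $\omega\in\Omega$. Then
$$
\pe_\omega\|Af_\omega\|_2^2~\le~q^{2/k}\,\Big\|\big(\pe_\omega(Mf_\omega)^2\big)^{1/2}\Big\|_p^2 .
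$$
\end{lem}
\begin{proof}
Define
$$
F_{u,\omega}(x)=f_\omega(u,x),\qquad \phi(u,\omega)=\pe_x\big[(Mf_\omega)(u,x)^2\big],\qquad \Phi(u)=\big(\pe_\omega\phi(u,\omega)\big)^{1/2}.
$$
As $p\ge2$, Jensen's inequality shows that $\|\Phi\|_p$ is at most the $p$--norm in the statement. So it suffices to prove the bound $q^{2/k}\|\Phi\|_p^2$.

Since $0\le f_\omega\le qMf_\omega$ and $Mf_\omega$ is constant on orbits, for fixed $u$ and $1\le s\le2$ we have
$$
\pe_x f_\omega^s\le q^{s-1}\pe_x\big[f_\omega(Mf_\omega)^{s-1}\big]=q^{s-1}\pe_x(Mf_\omega)^s\le q^{s-1}\phi(u,\omega)^{s/2}.
$$
In particular,
\begin{equation}\label{eq:norms}
\|F_{u,\omega}\|_2^2\le q\,\phi(u,\omega),\qquad\|F_{u,\omega}\|_{2k/(2k-1)}^2\le q^{1/k}\phi(u,\omega).
\end{equation}

Put $F_{v,\omega}(y)=\pe[F_{u,\omega}(y\circ\pi)\mid v]$. The function $(Af_\omega)(v,\cdot)$ is obtained from $F_{v,\omega}$ by multiplying each Fourier coefficient of degree $j$ by $\rho^j$. As $\rho^{2k}=1/q$, its squared $2$--norm is at most $\|F_{v,\omega}^{\le k}\|_2^2+\|F_{v,\omega}\|_2^2/q$. Lemma \ref{lem:fourier}, convexity of squared norms and (\ref{eq:norms}) now give
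\begin{equation}\label{eq:first}
\pe_\omega\|Af_\omega\|_2^2\le\big(2(2k)^kq^{1/k}+1\big)\|\Phi\|_2^2+KJ,\qquad\mbox{where }J=\pe_{v,\omega}\max_i\Inf_i(F_{v,\omega}).
\end{equation}

We bound $J$ as follows. Call a label $j$ \emph{heavy} for $(u,\omega)$ if $\Inf_j(F_{u,\omega})>\phi(u,\omega)/(2K)$. By (\ref{eq:norms}), there are at most $H$ heavy labels, and every influence is at most $q\,\phi(u,\omega)$. The triangle inequality gives
$$
\sqrt{\Inf_i(F_{v,\omega})}\le\pe\Big[\sqrt{\phi(u,\omega)/(2K)}~\Big|~v\Big]
+\pe\Big[\sqrt{q\,\phi(u,\omega)}\;\mathbf 1\{\pi^{-1}(i)\mbox{ is heavy for }(u,\omega)\}~\Big|~v\Big].
$$
Let $(u,v,\pi)$ and $(u',v,\pi')$ be two random edges that are independent given $v$. Let $\Omega^*$ be the set of $\omega$ for which $\pi(j)=\pi'(j')$ for some $j$ heavy for $(u,\omega)$ and some $j'$ heavy for $(u',\omega)$. This set depends on the two edges. Squaring the last inequality, we obtain for every $i$ that
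$$
\Inf_i(F_{v,\omega})\le\frac1K\,\pe[\phi(u,\omega)\mid v]+2q\,\pe\Big[\sqrt{\phi(u,\omega)\phi(u',\omega)}\;\mathbf 1\{\omega\in\Omega^*\}~\Big|~v\Big].
$$
Define a distribution on $\Omega$ by $\theta_u(\omega)=\pp[\omega]\,\phi(u,\omega)/\Phi(u)^2$; if $\Phi(u)=0$, let $\theta_u$ be any distribution. Then
\begin{equation}\label{eq:J}
KJ\le\|\Phi\|_2^2+2Kq\,\pe[\Phi(u)\Phi(u')\,\kappa],\qquad\mbox{where }\kappa=\sum_{\omega\in\Omega^*}\sqrt{\theta_u(\omega)\theta_{u'}(\omega)} .
\end{equation}
Note that $\sum_\omega\max(\theta_u(\omega),\theta_{u'}(\omega))\le2$. By the Cauchy--Schwarz inequality,
$$
0\le\kappa\le1\qquad\mbox{and}\qquad\kappa^2\le2\sum_{\omega\in\Omega^*}\min(\theta_u(\omega),\theta_{u'}(\omega)).
$$

To show that $\kappa$ is small on average, we build a labelling by correlated sampling, as in \cite{Hol,BHHRRS}. Take one infinite sequence of independent uniform points $(\omega,\tau)\in\Omega\times[0,1]$. For each $u$, let $\omega_u$ be the first entry of the first point with $\tau\le\theta_u(\omega)$. Considering the first point accepted by either $u$ or $u'$, we see that
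$$
\pp[\omega_u=\omega_{u'}=\omega]\ge\tfrac12\min(\theta_u(\omega),\theta_{u'}(\omega)).
$$
Independently for all $u$, choose two independent labels $\sigma(u)$ and $\sigma'(u)$, uniformly among those heavy for $(u,\omega_u)$, or arbitrarily if there are none. For each $v$, choose a random edge $(u',v,\pi')$ conditioned on $v$, and set $\sigma(v)=\pi'(\sigma'(u'))$.

Given the edges $(u,v,\pi)$ and $(u',v,\pi')$, we have $\omega_u=\omega_{u'}\in\Omega^*$ with probability at least $\kappa^2/4$. In that event, $\sigma$ satisfies $(u,v,\pi)$ with probability at least $H^{-2}$. Since the game has value at most $\eta$, it follows that $\pe\kappa^2\le4H^2\eta$.

Finally, $2/p+1/k=1$, so H\"older's inequality gives
$$
\pe[\Phi(u)\Phi(u')\,\kappa]\le\|\Phi\|_p^2\,(\pe\kappa^k)^{1/k}\le\|\Phi\|_p^2\,(4H^2\eta)^{1/k}.
$$
By (\ref{eq:eta}) and (\ref{eq:J}), $KJ\le2\|\Phi\|_p^2$. The right side of (\ref{eq:first}) is therefore at most $(2(2k)^kq^{1/k}+3)\|\Phi\|_p^2$. This is at most $q^{2/k}\|\Phi\|_p^2$ by the choice of $q$.
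\end{proof}

For a function on $X^R$, let $A_R$ and $M_R$ denote the application of $A$ and $M$, respectively, in each of the $R$ components.

\begin{cor}\label{cor:tensor}
For a no instance, every $f:X^R\to[0,\infty)$ satisfies $\|A_Rf\|_2\le q^{R/k}\|M_Rf\|_p$.
\end{cor}
\begin{proof}
We use induction on $R$. The case $R=1$ is Lemma \ref{lem:vector} with $|\Omega|=1$. For $R>1$, apply $A$ in the last $R-1$ components of $f$. The result is a family of nonnegative functions $f_\omega$ on $X$, indexed by $\Omega=(X')^{R-1}$.

For $x\in X$, let $f^x$ be the nonnegative function on $X^{R-1}$ obtained from $f$ by applying $M$ in the first component and evaluating that component at $x$. Operators acting on different components commute, so $(Mf_\omega)(x)=(A_{R-1}f^x)(\omega)$. Lemma \ref{lem:vector} and the induction hypothesis give
\[
\|A_Rf\|_2\le q^{1/k}\big(\pe_x\|A_{R-1}f^x\|_2^p\big)^{1/p}\le q^{R/k}\big(\pe_x\|M_{R-1}f^x\|_p^p\big)^{1/p}=q^{R/k}\|M_Rf\|_p. \qedhere
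\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pairs}]
Let $B_1$ and $B_2$ be disjoint copies of $X^R$. The group $\ff^R$ acts on $X^R$ componentwise, with orbits of size $L=q^R$.

To generate a random constraint, choose a random point of $(X')^R$. Obtain $b_1\in B_1$ by making an independent step in every component. Obtain $b_2\in B_2$ from the same point in the same way, independently. The constraint consists of the $L$ pairs
$$
\{b_1+z,\;b_2+z\},\qquad z\in\ff^R .
$$
Each of $b_1$ and $b_2$ is uniform. For every fixed $z$, the pair $(b_1+z,b_2+z)$ has the same distribution as $(b_1,b_2)$. Let $\sat^*(C)$ be the probability that $C$ satisfies the random constraint.

There are at most $|X|^{2R}$ possible constraints, and their probabilities can be computed in time $N^{O(R)}$. Let $|E|$ be the least power of two that is at least $L^{3D}|X|^{2R}$. List each constraint $e$ exactly $\lfloor|E|\,\pp[e]\rfloor$ times, and fill the remaining places with any of these constraints. Then $|\sat(C)-\sat^*(C)|\le L^{-3D}$ for all $C$.

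\smallskip
\noindent\emph{Case 1: a yes instance.} Let $\sigma$ be a labelling of value at least $1/3$. Let $T$ consist of both copies of $\{(u,x)\in X:x_{\sigma(u)}=0\}^R$, so that $\mu(T)=1/L$. The set $T$ satisfies the random constraint if, in every component, the ends $(u,x)$ and $(u',x')$ of the two steps have $x_{\sigma(u)}=x'_{\sigma(u')}$. Indeed, we can take these common values as the entries of $z$.

In one component, this equality holds if both edges are satisfied by $\sigma$ and both steps keep the coordinate $\sigma(v)$. By the Cauchy--Schwarz inequality, this has probability at least $\rho^2/9\ge q^{-2/k}$. Hence
$$
\sat(T)\ge L^{-2/k}-L^{-3D}\ge L^{-3/k}\ge L^{-\gamma}.
$$

\noindent\emph{Case 2: a no instance.} Given $C\subseteq B$, let $C'\subseteq X^R$ be the set of points with at least one copy in $C$. Put $\zeta=\sqrt L\,\mu(C')$, so that $\zeta\le2\sqrt L\,\mu(C)$. Call an orbit \emph{crowded} if it contains more than $\sqrt L$ points of $C'$. The union of the crowded orbits has density at most $\zeta$.

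Let $f$ be the indicator function of the points of $C'$ outside the crowded orbits. Then $M_Rf\le L^{-1/2}$ everywhere, and $\pe M_Rf\le\zeta L^{-1/2}$. It follows that $\|M_Rf\|_p^2\le\zeta^{2/p}/L$.

If $C$ satisfies the random constraint, then either $b_1$ or $b_2$ lies in a crowded orbit, or $f(b_1+z)f(b_2+z)=1$ for some $z$. By the union bound and Corollary \ref{cor:tensor},
$$
\sat^*(C)\le2\zeta+L\,\pe[f(b_1)f(b_2)]=2\zeta+L\|A_Rf\|_2^2\le2\zeta+L^{2/k}\zeta^{1-1/k}.
$$
Treating $\zeta\ge L^{-8D}$ and $\zeta<L^{-8D}$ separately, we see that $\zeta^{1-1/k}\le L^{8D/k}\zeta+L^{-4D}$. Since $L^{1/k}\ge9$ and $k\ge11D/\gamma$, we conclude that
\[
\sat(C)\le3L^{10D/k}\zeta+2L^{-3D}\le6L^{1/2+10D/k}\mu(C)+L^{-2D}\le L^{1/2+\gamma}\mu(C)+L^{-2D}. \qedhere
\]
\end{proof}

\end{document}
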